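# SPHERICAL MAXIMAL OPERATORS AT THE EXPONENT $d/(d-1)$

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $\sigma_t$ be the normalized surface measure on the sphere of radius $t$ in $\mathbb R^d$, and let $A_tf=f*\sigma_t$. For a nonempty set $E\subset(0,\infty)$ we consider

$$\mathcal M_Ef(x)=\sup_{t\in E}|A_tf(x)|,$$

defined initially for continuous $f$. By the theorems of Stein [12] and Bourgain [2], every such operator is bounded on $L^p$ for $p>d/(d-1)$. We ask for which $E$ this remains true at

$$p=\frac d{d-1},$$

and $p$ has this value throughout.

Let $E^k=E\cap[2^k,2^{k+1}]$, and let $N(E,\delta)$ be the least number of intervals of length $\delta$ which cover $E$. Seeger, Wainger and Wright [10] computed the critical exponent of $\mathcal M_E$ from these numbers. In [11] they found, for $d\ge3$, the exact conditions for weak and strong type $(p,p)$ on *radial* functions.

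For general functions and $d\geq 3$, restricted weak type holds for every $E$ by Bourgain [1]. Seeger, Tao and Wright [9] extended the strong type criterion of [11] to sets which can be split efficiently into equally spaced pieces. For the same class they proved weak type under a condition that is too strong by a factor $\log\log(1/\delta)$. They conjectured that the radial weak type condition is the correct one; see also Roos and Seeger [8, Problem 3.4]. We prove that both radial criteria hold for all functions and all sets $E$ when $d\ge4$.

**Theorem 1.1.** *Let $d\ge4$. Then $\mathcal M_E$ is of weak type $(p,p)$ if and only if*

$$\mathcal A=\sup_{k\in\mathbb Z}\,\sup_{n\ge1}\,N(E^k,2^{k-n})\,2^{-n}n^{1/(d-1)}<\infty. \tag{1.1}$$

*The operator norm is comparable to $\mathcal A^{1/p}$.*

**Theorem 1.2.** *Let $d\ge4$. Then $\mathcal M_E$ is bounded on $L^p(\mathbb R^d)$ if and only if*

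$$\mathcal B=\sup_{|I|\ge1}\frac1{|I|}\sum_{k\in I}\sum_{1\le n\le|I|}N(E^k,2^{k-n})\,2^{-n}n^{1/(d-1)}<\infty, \tag{1.2}$$

*where $I$ ranges over intervals. The operator norm is $O(\mathcal B^{1/p})$.*

Stein's maximal principle [13, Ch. X, §2] turns Theorem 1.1 into a criterion for pointwise convergence.

**Corollary 1.3.** *Let $d\ge4$ and $t_j\to0$. Then $A_{t_j}f\to f$ almost everywhere for every $f\in L^{d/(d-1)}(\mathbb R^d)$ if and only if $\{t_j\}$ satisfies (1.1).*

*Remarks.* (i) If $E\subset[1,2]$ then $\mathcal B\lesssim\mathcal A$, so $\|\mathcal M_E\|_{L^p\to L^p}\approx\mathcal A^{1/p}$. Both parts of [8, Problem 3.4] therefore have an affirmative answer for $d\ge4$.

(ii) The set $\{2^k(1+[\log(2+\nu)]^{-1/(d-1)}):k\in\mathbb Z,\ \nu\ge1\}$ satisfies (1.1). Weak type for this example was left open in [9].

(iii) We do not treat $d\le3$, exponents below $d/(d-1)$, or the intermediate Lorentz spaces. At the exponent $1$ the radial criterion is known to be insufficient [15].

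The main difficulty is to show that a single choice of radii $t(x)$ cannot imitate the radial examples at many scales at once. If it did, certain families of intervals would nearly tile a larger interval for a large set of directions. Proposition 4.1 rules this out. It is a quantitative relative of the Besicovitch projection theorem (compare [14]), but no projection theorem is used in its proof.

In §2 we reduce the theorems to a distributional inequality, and in §3 we reduce that inequality to a packing estimate. The packing estimate is proved in §4, assuming Proposition 4.1. That proposition is proved in §§5–6.

We write $x=(x',x_d)$, and $\operatorname{av}_Af$ for the mean of $f$ over $A$. The Hardy–Littlewood maximal operator is $M$. Constants $c$, $C$ and those implicit in $\lesssim$, $\approx$ depend only on $d$ and on fixed auxiliary functions, unless we say otherwise.

## 2. Preliminaries

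**Necessary conditions.** The necessity of (1.1) and (1.2), and the lower bound for the norm in Theorem 1.1, follow from the radial examples in [11, §2]. Only sufficiency needs proof.

**The local estimate.** Let $E\subset[1,2]$. For $l\ge0$ put

$$\mathcal J_l=\{j:2^l\le j<2^{l+1}\},\qquad E(l)=\{t:\operatorname{dist}(t,E)\le4\cdot2^{-2^{l-1}}\}.$$

Let $e_l$ be any numbers with

$$|E(l)|\le e_l,\qquad e_{l+1}\le2^{-1/d}e_l,\qquad e_l\ge2^{-10l}. \tag{2.1}$$

Let $\psi$ be smooth and supported in the unit ball, with vanishing moments up to order $d$. Put $\psi_j=2^{jd}\psi(2^j\cdot)$. For a measurable $t:\mathbb R^d\to E$ and $j\in\mathcal J_l$ define

$$T_jg(y)=\frac1{2^je_l}\int g(x)\,\psi_j*\sigma_{t(x)}(x-y)\,dx,\qquad d\nu_j=e_l2^{jd}\,dy.$$

Let $\Sigma_j(y)=\{x:||x-y|-t(x)|\le2^{-j}\}$, and let $B_mg(y)$ be the mean of $|g|$ over the ball of radius $2^m$ about $y$. Then

$$|T_jg(y)|\lesssim e_l^{-1}\int_{\Sigma_j(y)}|g|\lesssim\|g\|_\infty, \tag{2.2}$$

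$$\|T_jg\|_{L^2(\nu_j)}\lesssim\|B_{-j}g\|_2. \tag{2.3}$$

The first is a kernel bound. The second follows by duality from

$$\Big\|\sup_{t\in E,\,|z|\le2^{-j}}|\psi_j*\sigma_t*f(\cdot+z)|\Big\|_2\lesssim N(E,2^{-j})^{1/2}2^{-j(d-1)/2}\|f\|_2,$$

the usual consequence of the decay of $\widehat{\sigma_t}$ and Sobolev embedding.

**Proposition 2.1.** *Let $d\ge4$, $|g|\le1_X$ and $n_j=\nu_j\{|T_jg|>\lambda\}$. Then*

$$\sum_l2^{-l}\sum_{j\in\mathcal J_l}n_j\lesssim\lambda^{-3.95}|X|,\qquad\sum_l\max_{j\in\mathcal J_l}n_j\lesssim\lambda^{-6}|X|.$$

We first derive the theorems from this. For $0\le m\le j$ we have $\|B_{m-j}T_jg\|_\infty\lesssim2^{-m}\|g\|_\infty$. Indeed, the values of $T_jg$ on a ball of radius $2^{m-j}$ depend only on $g$ in a set of measure $O(2^me_l)$, and (2.3) applies.

Put $a_j(r)=\|B_{m-j}T_jg\|_{L^r(\nu_j)}$ for $j\ge m$, and $a_j(r)=0$ otherwise. Marcinkiewicz interpolation gives

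$$\sum_l2^{-l}\sum_{j\in\mathcal J_l}a_j(r)^r\lesssim2^{-cm}\|g\|_r^r,\qquad r=3.96. \tag{2.4}$$

It gives the same bound for $r=d+7$, with the mean over $\mathcal J_l$ replaced by the maximum. We linearize $B_{m-j}$ and interpolate these two mixed norm estimates by the complex method. For some $u>d$ this yields

$$\sum_l\Big(2^{-l}\sum_{j\in\mathcal J_l}a_j(d)^u\Big)^{d/u}\lesssim2^{-cm}\|g\|_d^d. \tag{2.5}$$

For $m=0$ both estimates also hold with $B_{-j}$ omitted.

**Proof of Theorems 1.1 and 1.2.** We may suppose that $E$ is finite and linearize by $t:\mathbb R^d\to E$. Choose a smooth $\varphi$ of integral one such that $\psi=\varphi-\varphi_{-1}$ is as above. For $t\in E^k$ we have $|A_t(\varphi_{-k}*f)|\lesssim Mf$. Let $g_k=g1_{\{2^k\le t(x)<2^{k+1}\}}$ and

$$F_{k,j}(y)=\int g_k(x)\,\psi_{j-k}*\sigma_{t(x)}(x-y)\,dx,\qquad F=\sum_k\sum_{1\le j\le j_0}F_{k,j}.$$

By duality we need, uniformly in $j_0$, the bound $\|F\|_d\lesssim\mathcal A^{1/p}|X|^{1/d}$ for $|g|\le1_X$, and the bound $\|F\|_d\lesssim\mathcal B^{1/p}\|g\|_d$ in general.

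As in [7], we combine the frequencies with the Fefferman–Stein sharp function [3]. Consider the oscillation of $F$ on the ball of radius $2^n$ about $y$. The terms with $k\le n$ contribute $O((M|g|^2(y))^{1/2})$, by the $L^2$ case of Stein's theorem. In the other terms put $i=j-k$ and $m=n+i<j$, and use Poincaré's inequality when $m<0$. We obtain

$$\|F\|_d\lesssim\|g\|_d+\Gamma_*+\sum_{m\ge0}\Gamma_m,$$

where

$$\Gamma_m^d=\sum_i\Big\|\sum_{k>m-i}B_{m-i}F_{k,k+i}\Big\|_d^d,\qquad\Gamma_*^d=\sum_i\Big\|\sum_{k>-i}2^{-i}|\nabla F_{k,k+i}|\Big\|_d^d.$$

The term $\Gamma_*$ is estimated like $\Gamma_0$, with $\nabla\psi$ in place of $\psi$.

Suppose that $e_l^k$ satisfies (2.1) for $2^{-k}E^k$, and put $H_{k,j}=B_{m+k-j}F_{k,j}$. Scaling gives

$$H_{k,j}\lesssim2^je_l^k\|g\|_\infty,\qquad\|H_{k,j}\|_r^r=(2^je_l^k)^{r-d}(e_l^k)^{d-1}a_{k,j}(r)^r,$$

where the $a_{k,j}$ satisfy (2.4) and (2.5) with $g_k$ on the right.

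For Theorem 1.1 take $e_l^k=C\mathcal A2^{-l/(d-1)}$, so that $h_j=2^je_l^k$ grows geometrically. If $0\le H_j\lesssim h_j$ and $r<d$, then

$$\Big(\sum_jH_j\Big)^d\lesssim\sum_jh_j^{d-r}H_j^r.$$

To see this, call the right side $T^d$ and split the sum at $h_j=T$ (compare [5]). Now (2.4) gives $\Gamma_m^d\lesssim2^{-cm}\mathcal A^{d-1}|X|$, as required.

For Theorem 1.2 take

$$e_l^k=\sum_{n\ge0}2^{n/d}\big(|(2^{-k}E^k)(l+n)|+2^{-10(l+n)}\big).$$

Since $1/d<p-1$, condition (1.2) implies $\sum_{k\in I}\sum_{2^l\le|I|}2^{lp}e_l^k\lesssim\mathcal B|I|$. Let $b_i\ge0$ and $\sum b_i^p=1$. By Hölder's inequality and (2.5),

$$\sum_{i,k}b_i\|H_{k,k+i}\|_d\lesssim2^{-cm}\|g\|_d\Big(\sum_{k,l}2^{lp}e_l^k\Big[2^{-l}\sum_{i+k\in\mathcal J_l}b_i^{u'}\Big]^{p/u'}\Big)^{1/p}.$$

As $p/u'>1$, the last factor is $O(\mathcal B^{1/p})$ by the Carleson embedding theorem. $\square$

## 3. Reduction to a packing estimate

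In this section and the next we prove Proposition 2.1. We may assume that $\lambda$ is small. Put $L=\log(1/\lambda)$ and $\epsilon=\lambda^{100}$, and let $\eta\approx\epsilon^6$ be a power of two.

By (2.3) each $n_j$ is $O(\lambda^{-2}|X|)$, so we may discard the $O(L)$ values of $l$ with $2^l\le\eta^{-2}$. At the cost of a factor $O(L)$ we restrict $l$ to a finite arithmetic progression of step $l_*$, where $2^{l_*}\ge10^3/\eta$ and $2^{-l_*/d}\le\epsilon$. Put $\alpha=\alpha_l=\eta2^l$. Then $2^{-\alpha}$ is smaller than any fixed power of $\lambda2^{-l}$.

By partitioning both variables and applying rigid motions, we may assume that $y$ lies in a small ball $\Omega$ about the origin and that $X\subset Q_0\times[1/2,3]$. Here $Q_0$ is a small cube about the origin of $\mathbb R^{d-1}$. The sizes of $\Omega$ and $Q_0$ depend only on $d$.

**Centers.** Run through the indices $j$ in decreasing order. At step $j\in\mathcal J_l$, look for $y\in\Omega$ such that the unassigned part of $X\cap\Sigma_j(y)$ has measure at least $c_1\lambda e_l$. Assign the center $y(x)=y$ to that part, and repeat as long as possible. Only finitely many centers occur.

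Put $\rho(x)=|x-y(x)|$, and let $X_l$ be the set of points assigned at steps $j\ge2^l$. For a dyadic cube $P$ of generation $a\in[2^{l-1},2^{l+2}]$, that is of side $2^{-a}$, put

$$X_P=\{x\in X_l:y(x)\in P\}.$$

Then $|X_P|\lesssim e_l$. The position of the dyadic grid will be chosen below.

Fix $y\in\Omega$ and $j\in\mathcal J_l$. The points not assigned at steps $\ge j$ occupy measure less than $c_1\lambda e_l$ in $\Sigma_j(y)$. Next consider a set assigned at a step $\tilde j\ge j$, $\tilde j\in\mathcal J_{\tilde l}$, to a center $\tilde y$ with $|\tilde y-y|\ge2^{\alpha-j}$. Its points in $\Sigma_j(y)$ satisfy

$$|x-\tilde y|\in E(\tilde l),\qquad\big||x-y|-|x-\tilde y|\big|\le2^{1-j}.$$

On a sphere about $\tilde y$ the second condition defines a band of measure $O(2^{-\alpha})$. So these points form a fraction $O(\lambda^{-1}2^{-\alpha})$ of the set. All such sets together occupy much less than $\lambda e_l$ in $\Sigma_j(y)$.

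Let $k(j)$ be the multiple $k$ of $\alpha$ with $k+10\alpha\le j<k+11\alpha$. If $c_1$ is small, (2.2) now shows that $|T_jg(y)|>\lambda$ implies

$$|T_j[g1_{X_P}](y)|\ge c_2\lambda \tag{3.1}$$

for some $P$ of generation $k(j)+\alpha$. Such a cube is *heavy*, meaning that $|X_P|\ge c_3\lambda e_l$.

**Good scales.** For a set $Y$ of assigned points, let $f_Y(\theta,t)$ be the density of the image of $1_Y\,dx$ under $x\mapsto(x',\rho(x))$. Let $\mathbb E_a$ denote averaging in $t$ over dyadic intervals of length $2^{-a}$.

Fix a heavy cube $P_0$ of generation $2^{l-1}$. Its heavy subcubes of generation at most $2^{l+2}$ form a tree with $O(1/\lambda)$ branches. On each branch, mark the last generation and the generations at which $|X_P|$ crosses a multiple of $\epsilon^2e_l$.

In each stretch between marks let $P^\circ$ be the last cube and $Y=X_{P^\circ}$. For $a$ in the stretch we have $\mathbb E_af_Y\lesssim1$, so the increasing sequence $\|\mathbb E_af_Y\|_2^2$ is $O(e_l)$. Mark also the generations at which it crosses a multiple of $\epsilon^2e_l$. There are $O(\lambda^{-1}\epsilon^{-4})$ marks in all.

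A multiple $k\in[2^{l-1},2^{l+1}]$ of $\alpha$ is *good for $P_0$* if $[k,k+11\alpha]$ contains no mark. All but a fraction $\epsilon$ of these multiples are good. If $k$ is good, each heavy $P\subset P_0$ of generation $k+\alpha$ has a *core* $P^\circ\subset P$ of generation at least $k+11\alpha$, such that $Y=X_{P^\circ}$ satisfies

$$|X_P\setminus Y|\le\epsilon^2e_l,\qquad\|\mathbb E_{k+11\alpha}f_Y-\mathbb E_kf_Y\|_2^2\le\epsilon^2e_l. \tag{3.2}$$

Call $P$ *exceptional* if $\operatorname{dist}(P^\circ,\partial P)<2^{-k-2\alpha}$. In that case half of $X_P$ has centers within $2^{1-k-2\alpha}$ of the grid hyperplanes of generation $k+\alpha$. For a fixed center and a randomly translated grid this has probability $O(2^{-\alpha})$. We can therefore fix the grid so that

$$\sum_{P\text{ exceptional}}|X_P|\le|X|, \tag{3.3}$$

the sum being over all $l$ and $k$.

**Rods.** Let $P$ be as above and not exceptional, and let $I$ be a dyadic interval of length $2^{-k}$. The set

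$$R=\{x\in X_P:\rho(x)\in I\}$$

is a *rod* if the following three conditions hold.

- **(R1)** $\tau_R:=|R|/|I|\ge c_4\lambda$.
- **(R2)** Put $h_R=2^{-k-9\alpha}$. Call a dyadic interval $I'\subset I$ of length $h_R$ *full* if $|\{x\in Y:\rho(x)\in I'\}|\ge\tau_R|I'|/2$. The intervals that are not full have total length at most $\epsilon|I|$.
- **(R3)** $|I\cap E(l+l_*)|\le|I|/4$.

We always have $\tau_R\lesssim1$ and $I\subset E(l)$. With $R_\theta=\{s:(\theta,s)\in R\}$, define the energy

$$\mathcal E(R)=|I|^{-1}\int|R_\theta|^2\,d\theta\gtrsim\tau_R|R|.$$

The intervals violating (R1) account for at most $c_4\lambda e_l$ of $X_P$. The remaining intervals violating (R2) account for $O(\epsilon\lambda^{-2}e_l)$, by (3.2) and Chebyshev's inequality. Those violating (R3) account for $O(\epsilon e_l)$, by (2.1).

Take $c_4$ small, let $Z$ be the part of $Y$ covered by the rods of $P$, and put $\mathcal E(P)=\sum_R\mathcal E(R)$. Then $\mathcal E(P)\gtrsim\lambda^2e_l$, and (3.1) implies $|T_j[g1_Z](y)|\gtrsim\lambda$. If $k(j)=k$, the centers of $Z$ lie within $O(2^{-j})$ of each other. Hence by (3.2)

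$$\|B_{-j}1_Z\|_2^2\lesssim\|\mathbb E_jf_Z\|_2^2\le\mathcal E(P)+\epsilon^2e_l\lesssim\mathcal E(P).$$

By (2.3), the set where (3.1) holds has $\nu_j$-measure $O(\lambda^{-2}\mathcal E(P))$. This is also true for exceptional $P$ if we put $\mathcal E(P)=|X_P|$.

For each $P_0$ choose a good $k$ which maximizes $\sum_{P\subset P_0}\mathcal E(P)$. Call the maximum $\mathcal E^*(P_0)$, and keep only the rods belonging to this $k$. If $k(j)$ is good, the cubes in $P_0$ contribute $O(\lambda^{-2}\mathcal E^*(P_0))$ to $n_j$. For any $j$ they contribute $O(\lambda^{-2}e_l)$. If they contribute at all, there is a heavy cube for some good $k\le k(j)$, and then $\lambda^{-2}e_l\lesssim\lambda^{-4}\mathcal E^*(P_0)$.

Only a fraction $O(\epsilon)$ of the $j\in\mathcal J_l$ have a bad $k(j)$. In view of (3.3) and the inequality $2+21/11<3.95$, Proposition 2.1 follows from the next estimate.

**Proposition 3.1.** *The chosen rods satisfy $\sum_R\mathcal E(R)\lesssim\lambda^{-21/11}L^C|X|$.*

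## 4. Estimates for rods

For $z=(y,t)$ and $\theta\in Q_0$ let

$$\gamma_z(\theta)=y_d+\sqrt{t^2-|\theta-y'|^2},\qquad\pi_\theta(y,I)=\{\gamma_{(y,t)}(\theta):t\in I\}.$$

With $z(x)=(y(x),\rho(x))$ we have $x_d=\gamma_{z(x)}(x')$. The following result is proved in §§5–6.

**Proposition 4.1.** *Let $d\ge4$, $y_0\in\Omega$, and let $I\subset[1/2,3]$ be an interval with $|I|\le\delta$. Let $(y_a,I_a)$ be finitely many points and intervals with*

$$|y_a-y_0|\le\delta|I|,\qquad I_a\subset I,\qquad\Big|\bigcup_aI_a\Big|\le|I|/4.$$

*Put $N_\theta=\sum_a1_{\pi_\theta(y_a,I_a)}$ and*

$$\mathfrak c(\theta)=\frac{\|N_\theta-1_{\pi_\theta(y_0,I)}\|_1}{|\pi_\theta(y_0,I)|}.$$

*Then $|\{\theta\in Q_0:\mathfrak c(\theta)\le\delta\}|\lesssim\delta^{4/7}$.*

Losing a factor $O(L)$, we consider only rods with $\tau\le\tau_R<2\tau$, where $\lambda\lesssim\tau\lesssim1$. Any two rods are nested or disjoint. The *children* of $R$ are the maximal rods strictly contained in $R$. For each rod fix a center $y_R$ in its core, depending only on the cube $P$. Fix also $z_R=z(x)$ for some $x\in R$.

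By (R3), Proposition 4.1 applies for every $\delta\ge\epsilon$ to $(y_R,I_R)$ and the pairs $(y_S,I_S)$, where $S$ ranges over the children of $R$. Write $\mathfrak c(R,\theta)$ for the resulting quantity. We have $\sum_S|I_S|\le2|I_R|$, so $\mathfrak c\lesssim1$. Moreover

$$\mathfrak c\le2\mathfrak o+\mathfrak d+O(\epsilon),\qquad\mathfrak o(R,\theta)=\frac{\int(N_\theta-1)_+}{|\pi_\theta(y_R,I_R)|},\qquad\mathfrak d(R)=1-\frac{\sum_S|I_S|}{|I_R|}. \tag{4.1}$$

Fix a rod $R_0$ and an integer $n\approx\lambda^{-10}$. Each $x\in R_0$ lies in a finite chain $R_0\supset R_1\supset\cdots$ of successive children. Let $\mathbb P$ be the uniform probability on pairs $(x,\theta)\in R_0\times Q_0$. An event is *negligible* if its $\mathbb P$-probability is $O(\lambda^{100})$. Finally put

$$\mathcal D_R(z,\theta,r)=r^{-1}|\{x\in R:|\gamma_{z(x)}(\theta)-\gamma_z(\theta)|\le r\}|.$$

**Lemma 4.2.** *Let $0\le i_0\le N\le n$ and $K\ge1$. Outside a negligible event the following holds. If $R_N$ exists and*

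$$\mathcal D_{R_{i_0}}(z_{R_N},\theta,r)\le K\tau\quad\text{for all }r\ge|I_{R_N}|, \tag{4.2}$$

*then $\sum_{i=i_0}^N\mathfrak c(R_i,\theta)\lesssim K^2L$.*

**Proof.** It suffices to sum over $i\le N-3$.

*The terms $\mathfrak d$.* Put $V_i=|I_{R_i}|/|R_i|$, with $V_i=0$ if the chain has ended. The conditional mean of $V_{i+1}$ given $R_i$ is $(1-\mathfrak d(R_i))V_i$. So $V_m\exp\sum_{i_0\le i<m}\mathfrak d(R_i)$ is a supermartingale. Since all nonzero $V_i$ are comparable, $\sum\mathfrak d(R_i)\lesssim L$ outside a negligible event.

*Overlaps.* For a rod $S$, let $I_S^\circ$ be the set of $t\in I_S$ with the following two properties. The distance from $t$ to the endpoints is at least $\epsilon|I_S|$. The maximal function of the union of the intervals that are not full is at most a small constant $c_5$ at $t$. By (R2), $|I_S\setminus I_S^\circ|\lesssim\epsilon|I_S|$.

Let $H_i$ be the event that either the chain ends with $R_{i+1}$, or $R_{i+2}$ exists and $z=z_{R_{i+2}}$ satisfies

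$$\operatorname{dist}\big(|(\theta,\gamma_z(\theta))-y_S|,I_S^\circ\big)\le Ch_S \tag{4.3}$$

for some child $S\ne R_{i+1}$ of $R_i$ with $h_S\ge h_{R_{i+1}}$.

Order the children so that $h_S$ is nonincreasing. Up to an error $O(\epsilon|I_{R_i}|)$, the integral $\int(N_\theta-1)_+$ equals

$$\sum_{S'}\Big|\pi_\theta(y_{S'},I_{S'}^\circ)\cap\bigcup_{S<S'}\pi_\theta(y_S,I_S^\circ)\Big|.$$

Almost every point of $I_{S'}^\circ$ lies in a full interval. It follows that $\mathbb P(H_i\mid R_i,\theta)\ge c\,\mathfrak o(R_i,\theta)-C\epsilon$. Along even $i$, and along odd $i$, the products of $\exp(\frac12\mathbb P(H_i\mid R_i,\theta)-1_{H_i})$ form supermartingales. Thus, outside a negligible event,

$$\sum\mathfrak o(R_i,\theta)\lesssim L+\sum1_{H_i}.$$

By (4.1) it remains to show that (4.2) allows only $O(K^2L)$ of the events $H_i$.

*Martingales in $\theta$.* Fix $R_N$, write $z_{R_N}=z=(y,t)$, and put $x(\theta)=(\theta,\gamma_z(\theta))$. If $H_i$ occurs, then (4.3) holds for this $z$ with a larger constant. The center $y$ is not in the cube $P$ of $S$. Otherwise (4.3) would give $t\in I_S$, and $R_N$ would meet $S$. Hence $|y-y_S|\ge2^{-k-2\alpha}$, where $k$ and $\alpha$ are the parameters of $S$.

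Let $\phi_{\tilde y}(\theta)=|x(\theta)-\tilde y|$. Then

$$|\nabla\phi_{\tilde y}|\approx|y-\tilde y|\sin\angle(x(\theta)-y,\,y-\tilde y),\qquad|\nabla^2\phi_{\tilde y}|\lesssim|y-\tilde y|.$$

For each $l$ there are $O((\lambda e_l)^{-1})$ points $y_S$. After removing a negligible set of $\theta$, the sine is therefore at least $2^{-\alpha}$ for all $y_S\ne y$.

Call a dyadic subcube $J$ of $Q_0$ *adapted* to $S$ if, for all $\tilde y$ in the core of $S$, the gradient $\nabla\phi_{\tilde y}$ stays on $J$ within $cv$ of one vector of length $v\ge2^{-k-4\alpha}$. Let $f_{\tilde y}$ be the density of $\rho$ on $\{x\in S:y(x)=\tilde y\}$, and put

$$\xi_S(\theta)=\sum_{\tilde y\text{ in the core of }S}f_{\tilde y}(\phi_{\tilde y}(\theta)).$$

If $J\ni\theta$ is adapted and has side $h$, a change of variables gives

$$\operatorname{av}_J\xi_S\lesssim\mathcal D_S(z,\theta,Cvh). \tag{4.4}$$

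If (4.3) holds, take $J\ni\theta$ with $vh$ a large constant multiple of $h_S$. Then $h\lesssim2^{-6\alpha}$, so $J$ is adapted. The image of normalized measure on $J$ under each $\phi_{\tilde y}$ has density $\gtrsim(vh)^{-1}$ on a common interval of length $\approx vh$. Most of that interval consists of full intervals, by the choice of $c_5$. Hence

$$\operatorname{av}_J\xi_S\ge c\tau. \tag{4.5}$$

Put $\Lambda_i=2^{l(R_i)}$. The side of this cube lies in $[2^{-4\Lambda_{i+1}},2^{-100\Lambda_i}]$.

Now reveal the dyadic cubes containing $\theta$ in order. At step $i$, wait for the first cube $J$ with side in that range which is adapted to a child $S\ne R_{i+1}$ of $R_i$, with $l(S)\le l(R_{i+1})$, and satisfies (4.5). If there is one, *start* the martingale of dyadic means of $\xi_S/\operatorname{av}_J\xi_S$. Each $H_i$ forces a start. The rods $S$ from different steps are disjoint subsets of $R_{i_0}$.

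Divide the starts into consecutive groups of $m=\lceil10C_1K\rceil$, where $C_1$ is a large constant. If a group is completed at step $i$, put $r=2^{-50\Lambda_{i+1}}$. For an incomplete group use $i=N-3$. Evaluate each martingale of the group at side $h\approx r/v$, with its own $v$. These are stopping times, and they precede all starts at later steps. Also $r\ge|I_{R_N}|$.

Say that the group *fails* if one of its martingales exceeds $C_1K$ by its evaluation time, or if the sum of the final values exceeds $C_1K$. By (4.4), no group fails when (4.2) holds.

Condition on the earlier groups, and let $q$ be the probability that the present group is completed. Stop each martingale when it first exceeds $C_1K$; it is then at most $2^dC_1K$. Each started martingale has mean one, so

$$mq\le C_1K+2^dC_1Km\,\mathbb P(\text{failure}).$$

Either $q\le1/2$ or the failure probability is $\gtrsim1/K$. So the group is completed without failure with probability at most $1-c/K$. The event that this happens $CKL$ times is negligible. Otherwise there are $O(K^2L)$ starts. $\square$

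**Proof of Proposition 3.1.** Let $\mathbb Q$ be the law of $(x,x')$ for $x$ uniform in $R_0$, and put

$$w_R(\theta)=|Q_0||R_\theta|/|R|\lesssim1/\tau.$$

On events determined by $R_N$ and $\theta$, the density of $\mathbb Q$ with respect to $\mathbb P$ is $w_{R_N}$. So for a given $K$, the conclusion of Lemma 4.2 holds for all $i_0$ and $N$ outside an event of $\mathbb Q$-probability $O(\lambda^{70})$.

Fix a dyadic $w$ with $1/4\le w\lesssim1/\tau$, and let $K=C/(\tau w)$. Given $R_{i_0}$ and $\theta$, the coordinate $x_d$ is $\mathbb Q$-uniform on $(R_{i_0})_\theta$. Suppose that $w_{R_{i_0}}(\theta)\ge w$. If $C$ is large, the weak type $(1,1)$ inequality on the line shows that (4.2) holds for all later $N$ with conditional probability at least $1/2$.

Begin at the first $i_0$ with $w_{R_{i_0}}\ge w$. Whenever (4.2) fails, begin again at the first index from there on with $w_{R_i}\ge w$. The expected number of beginnings is at most two. Therefore

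$$\mathbb E_{\mathbb Q}\sum_{i\le n}\mathfrak c(R_i,\theta)1_{\{w_{R_i}(\theta)\ge w\}}\lesssim(\tau w)^{-2}L.$$

Let $\beta_R(w)$ be the proportion of $x\in R$ with $w\le w_R(x')<2w$. By Proposition 4.1, the proportion which also has $\mathfrak c(R,x')\le\delta$ is $O(w\delta^{4/7})$ for $\delta\ge\epsilon$. Take $\delta=c(\beta_R/w)^{7/4}$; the rods for which this is less than $\epsilon$ are harmless since $n\epsilon\le1$. Summing over the first $n$ generations below $R_0$, and $R_0$ itself, we find

$$\sum_R\beta_R(w)^{11/4}|R|\lesssim\tau^{-2}w^{-1/4}L|R_0|. \tag{4.6}$$

There are $O(L)$ values of $w$, and $\sum_w\beta_R(w)\ge3/4$. Hence

$$\sum_R|R|\lesssim\tau^{-2}L^C|R_0|. \tag{4.7}$$

Now $\mathcal E(R)\lesssim\tau\sum_ww\beta_R(w)|R|$. Hölder's inequality with (4.6) and (4.7) gives

$$\sum_R\mathcal E(R)\lesssim L^C\tau^{-1}\sum_ww^{10/11}|R_0|\lesssim L^C\tau^{-21/11}|R_0|.$$

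By (4.7), generation $n$ covers at most half of $R_0$. We apply the estimate to the maximal rods, then to generations $n,2n,\dots$, and sum a geometric series. $\square$

## 5. Estimates for moving intervals

We turn to Proposition 4.1. From now on $\epsilon$ is a new small constant, depending only on $d$ and **chosen after all other constants**. Implicit constants are independent of $\epsilon$ unless indicated. We may assume that $\delta$ is small in terms of $\epsilon$.

Fix a dyadic cube $J_0\subset Q_0$ of side $\approx\epsilon^2$. It suffices to estimate $G=\{\theta\in J_0:\mathfrak c(\theta)\le\delta\}$. All cubes below are dyadic subcubes of $J_0$. Put $w(J)=|G\cap J|/|J|$. After deleting a null set from $G$, we have $w(J)>0$ whenever $J$ meets $G$.

A *particle* is a point $z=(y_a,t)$ with $t\in I_a$, labelled by $a$. We regard $\theta$ as time, $\gamma_z(\theta)$ as position and $\nabla\gamma_z(\theta)$ as velocity. Let $dz$ be a constant multiple of $dt$, normalized so that the positions have density $u_\theta=(1+O(\epsilon^2))N_\theta$. Define

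$$\|z-\tilde z\|_J=\operatorname{diam}(J)\sup_J|\nabla(\gamma_z-\gamma_{\tilde z})|.$$

**Lemma 5.1.** *Let $g=\gamma_z-\gamma_{\tilde z}$, $\ell=\operatorname{diam}J$ and $\mathfrak n=\|z-\tilde z\|_J$.*

*(i) On $J$ we have $|\nabla^2g|\lesssim\ell^{-2}\mathfrak n$, and $|\nabla g(\theta)|\gtrsim\ell^{-2}\mathfrak n|\theta-\theta_c|$ for some $\theta_c\in\overline J$.*

*(ii) If $J'\subset J$ has diameter $h\ell$, then $h^2\mathfrak n\lesssim\|z-\tilde z\|_{J'}\le h\mathfrak n$.*

*(iii) $\ell^2|t-\tilde t|\lesssim\mathfrak n\lesssim\ell(|y-\tilde y|+|t-\tilde t|)$.*

**Proof.** Put $b=\nabla\gamma_z$ and $\kappa=(t^2-|\theta-y'|^2)^{-1/2}$. Then $\nabla^2\gamma_z=-\kappa(\mathrm{Id}+b\otimes b)$, and $(y',t)\mapsto(b,\kappa)$ is bi-Lipschitz for each $\theta$. Let $\varrho=|y'-\tilde y'|+|t-\tilde t|$, so that $|\nabla g|+|\nabla^2g|\lesssim\varrho$. Either $|\nabla g|\approx\varrho$ throughout $J$, or $\nabla^2g$ is definite with eigenvalues of size $\approx\varrho$ throughout $J$. In both cases, if $\theta_c$ minimizes $|\nabla g|$,

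$$|\nabla g(\theta)|\approx|\nabla g(\theta_c)|+\varrho|\theta-\theta_c|.$$

All three statements follow. $\square$

Let $r_0=\delta|I|$. For $\theta\in G$, call $(z,\theta)$ *regular* if $\gamma_z(\theta)$ is not an endpoint of any $\pi_\theta(y_a,I_a)$, and

$$\operatorname{av}_{|s-\gamma_z(\theta)|\le r}|u_\theta(s)-1|\le\epsilon\qquad\text{for }0<r\le r_0.$$

A regular particle is alone at its position. By the weak type $(1,1)$ inequality, the irregular particles at each $\theta\in G$ have measure $O_\epsilon(\delta|I|)$.

The *cell* $\mathcal C=\mathcal C(z,\theta,r)$ consists of the particles within distance $r$ of $z$ at time $\theta$. Put

$$D_J(z_0;\mathcal C)=r^{-1}\int_{\mathcal C}\min\{1,\|\tilde z-z_0\|_J/r\}\,d\tilde z.$$

A regular $(z,\theta)$ is *foreign on* $J\ni\theta$ if $D_J(z;\mathcal C(z,\theta,r))\ge1/100$ for some $r\le r_0$. This says that $z$ separates from many of its neighbors as the time ranges over $J$.

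By Lemma 5.1(iii), two particles in a cell of radius $r\le r_0$ have $\|z-\tilde z\|_J\lesssim\operatorname{diam}(J)r_0$. For this reason all radii used in §6 will be much smaller than $r_0$.

Define

$$W(z,\theta)=\sup\{w(J)^{5/3}:(z,\theta)\text{ is foreign on }J\}$$

at regular points, with $\sup\emptyset=0$. Put $W=\epsilon^{-2}$ at irregular points. The operators

$$M_1f(z,\theta)=\sup_{J\ni\theta}\operatorname{av}_{G\cap J}|f(z,\cdot)|,\qquad M_2f(z,\theta)=1_{\rm reg}(z,\theta)\sup_{r\le r_0}r^{-1}\int_{\mathcal C(z,\theta,r)}|f(\cdot,\theta)|$$

are bounded on $L^\infty$ and of weak type $(1,1)$, for the measure $dz\,d\theta$ with $\theta\in G$. Rubio de Francia's iteration [4] gives a function $U\ge W$ with

$$\|U\|_{21/20}\le2\|W\|_{21/20},\qquad M_1U+M_2U\lesssim U. \tag{5.1}$$

**Proposition 5.2.** *If $\epsilon$ is small enough, then $U\ge4W$ at every regular point.*

This is proved in §6. The next lemma uses the fact that there are only finitely many intervals.

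**Lemma 5.3.** *Let $\theta\in G\cap J$, and let $\mathcal I$ be an interval of length at most $r_0/10$. Let $\mathcal F\subset\mathcal I$ be the set of positions $s$ of regular particles $z_s$ which are not foreign on $J$. Then*

$$\|z_s-z_{s'}\|_J\lesssim|s-s'|\qquad(s,s'\in\mathcal F).$$

*If $J\subset J^*$ and $\operatorname{diam}J=h\operatorname{diam}J^*$, then on $\mathcal F$:*

*(i) the total variation of $z_s$ with respect to $\|\cdot\|_{J^*}$ is $O(h^{-2}|\mathcal I\setminus\mathcal F|+\epsilon|\mathcal I|)$;*

*(ii) the total variation of $\operatorname{diam}(J^*)\nabla\gamma_{z_s}(\theta)$ is $O(h^{-1}|\mathcal I\setminus\mathcal F|+\epsilon|\mathcal I|)$.*

**Proof.** Take $r=10|s-s'|$. The two cells of radius $r$ share most of their mass. So some particle is within $r$ of both $z_s$ and $z_{s'}$ with respect to $\|\cdot\|_J$. This proves the first claim.

The endpoints of the $\pi_\theta(y_a,I_a)$ cut $\mathcal F$ into finitely many pieces, and on each piece $a$ is constant. There both maps have slope $O(\epsilon)$, by Lemma 5.1(iii). Consecutive pieces are separated by gaps in $\mathcal F$. Across those gaps we use the first claim and Lemma 5.1(ii). $\square$

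**Proof of Proposition 4.1, assuming Proposition 5.2.** By (5.1), $\|W1_{\rm reg}\|_{21/20}\le\|W1_{\rm irreg}\|_{21/20}$. Hence

$$\iint W^{21/20}\,dz\,d\theta\lesssim_\epsilon\delta|I||G|. \tag{5.2}$$

Fix $\theta\in G$. Let $\mathcal F\subset\pi_\theta(y_0,I)$ be the set of positions of regular particles not foreign on $J_0$. The radius $t$ is an $O_\epsilon(1)$-Lipschitz function of $s\in\mathcal F$. For $|s-s'|\le r_0/10$ this follows from Lemmas 5.3 and 5.1(iii). For larger distances it follows from $|t-t'|\lesssim|s-s'|+r_0$.

Suppose that $|\pi_\theta(y_0,I)\setminus\mathcal F|\le c_\epsilon|I|$, with $c_\epsilon$ small. Extend $t$ linearly across the gaps of $\overline{\mathcal F}$. The range has length at least $0.9|I|$, and the gaps account for at most $0.1|I|$ of it. This contradicts $|\bigcup I_a|\le|I|/4$.

So $W\ge w(J_0)^{5/3}$ on a set of particles of measure $\gtrsim_\epsilon|I|$. Now (5.2) gives $w(J_0)^{7/4}\lesssim_\epsilon\delta$. $\square$

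The rest of this section shows that particles moving much faster than their surroundings are rare. We first record that slow surroundings stay slow.

**Lemma 5.4.** *Let $\theta,\theta'\in J$, $r>0$, $R\ge1$ and $g_z=(\gamma_z-\gamma_{z_0}-s_0)/r$ for a constant $s_0$. Put*

$$\mathfrak m(\theta,R)=r^{-1}\int_{|g_z(\theta)|\le R}\min\{1,\|z-z_0\|_J/r\}\,dz.$$

*Suppose that $\mathfrak m(\theta,R+1)\le\Delta$. Suppose also that at both times the integral of $|u-1|$ over the positions with $|g|\le R+1$ is at most $\Delta r$. Then $\mathfrak m(\theta',R)\le4\Delta$.*

**Proof.** Take $r=1$. Let $\chi$ be $1$ on $[-R,R]$, $0$ outside $[-R-1,R+1]$, and linear in between. The particles with $|g_z(\theta)|\le R+1$ contribute at least $\int\chi-2\Delta$ to $\int\chi(g_z(\theta'))\,dz$. The whole integral is at most $\int\chi+\Delta$. So the other particles with $|g_z(\theta')|\le R$ have measure at most $3\Delta$. $\square$

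**Lemma 5.5.** *Let $\theta\in G\cap J$, $0<r=\|z-z_0\|_J\le r_0/10$ and $\epsilon\le\Delta\le c$. Suppose that*

$$D_J(z_0;\mathcal C(z,\theta,10r))\le\Delta,\qquad\operatorname{av}_{|s-\gamma_z(\theta)|\le10r}|u_\theta-1|\le\Delta.$$

*Then $U(z,\theta)\gtrsim w(J)^{5/3}\Delta^{-5/4}$.*

**Proof.** Rescale so that $r=\operatorname{diam}J=1$. Put $g_{\tilde z}=\gamma_{\tilde z}-\gamma_{z_0}-s_0$, with $s_0$ chosen so that $g_z(\theta)=0$. Call $J'\subset J$ *free* if, for some $\theta'\in G\cap J'$, the pair $(z,\theta')$ is regular and not foreign on $J'$. We claim that

$$\Big|\bigcup\{J':J'\text{ free}\}\Big|\lesssim\Delta^{3/4}. \tag{5.3}$$

Let $J'$ be free, with diameter $h$, and put $r'=\|z-z_0\|_{J'}\gtrsim h^2$. The cell $\mathcal C(z,\theta',r')$ contains mass at least $r'$ of *companions*, by which we mean particles with $\|\tilde z-z\|_{J'}\le r'/2$. Each companion has $\|\tilde z-z_0\|_J\ge r'/(2h)$. Lemma 5.4 then gives $h^3\lesssim\Delta$.

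Let $\theta_c$ be the point given by Lemma 5.1 for $g_z$. Discard the ball of radius $C\Delta^{1/4}$ about it; its measure is $O(\Delta^{3/4})$ because $d-1\ge3$. Cover the rest of $J$ by dyadic cubes $V$ of diameter $\approx c\varrho$ at distance $\varrho$ from $\theta_c$, with $O(1)$ cubes for each dyadic $\varrho$. Any free cube meeting $V$ is contained in $V$. On $V$ the vector $\nabla g_z$ is nearly constant, of length $v\gtrsim\varrho$.

Choose a coordinate direction in which the derivative of $g_z$ has size $\approx v$, and fix a line in this direction. Take finitely many maximal free cubes $J_\nu\subset V$ meeting the line. Let $h_\nu$ be their diameters, $\theta_\nu$ their times and $r_\nu\approx vh_\nu$ their radii, and put $p_\nu=g_z(\theta_\nu)$. By Vitali's lemma we may keep a fixed fraction of $\sum h_\nu$ and arrange that

$$|p_\nu-p_\mu|\ge10(r_\nu+r_\mu)\qquad(\nu\ne\mu).$$

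Then $|\theta_\nu-\theta_\mu|\lesssim|p_\nu-p_\mu|/v$. Add a node at distance one on each side of the $p_\nu$. Let $\chi_\nu$ be the piecewise linear hat function with peak at $p_\nu$ which vanishes at the other nodes. The sum $\chi=\sum\chi_\nu$ is $1$-Lipschitz.

Call $\tilde z$ *slow* if $\beta=\|\tilde z-z_0\|_J/v\le c$. Companions are not slow. For a slow particle, extend $p_\nu\mapsto g_{\tilde z}(\theta_\nu)$ linearly between the $p_\nu$ and by constants outside. This map is $C\beta$-Lipschitz, so it has a fixed point $p_*$. Thus

$$|g_{\tilde z}(\theta_\nu)-p_*|\lesssim\beta|p_\nu-p_*|,\qquad|p_*-g_{\tilde z}(\theta)|\le\|\tilde z-z_0\|_J.$$

At most two of the $\chi_\nu$ are nonzero at $p_*$. Using only those, we find

$$\sum_\nu\chi_\nu(g_{\tilde z}(\theta_\nu))\ge\chi(p_*)-C\beta\ge\chi(g_{\tilde z}(\theta))-C'\beta.$$

Integrate over the slow particles in $\mathcal C(z,\theta,10)$. The right side gives at least $\int\chi-C\Delta/\varrho$. On the left, regularity at $\theta_\nu$ and the presence of companions bound the $\nu$th term by $(1+C\epsilon)\int\chi_\nu-r_\nu/2$. It follows that $\sum r_\nu\lesssim\Delta/\varrho$, and so $\sum h_\nu\lesssim\Delta/\varrho^2$.

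By Fubini's theorem the free cubes in $V$ cover measure $O(\Delta\varrho^{d-4})$. Summing over $V$ proves (5.3).

If $(z,\theta')$ is regular, then all sufficiently small cubes containing $\theta'$ are free, by Lemma 5.1(iii). Let $J'$ be the maximal free cube containing $\theta'$. Then $J'\ne J$, and $(z,\theta')$ is foreign on the parent of $J'$. Hence $W(z,\theta')\gtrsim w(J')^{5/3}$.

By (5.3), the maximal free cubes with $w(J')\le cw(J)\Delta^{-3/4}$ contain at most half of $G\cap J$. On the rest of $G\cap J$, including the irregular times, $W\gtrsim w(J)^{5/3}\Delta^{-5/4}$. Now use $U\gtrsim M_1W$. $\square$

Call $(z,\theta)$ *$B$-tame for $J$* if

$$U(z,\theta)\le Bw(J')^{5/3}\qquad\text{whenever }\theta\in J'\subset J.$$

For $B<\epsilon^{-2}$ a tame point is regular. The cubes $J'\subset J$ with $w(J')<w(J)/4$ cover at most a quarter of $G\cap J$. With (5.1), this gives the following fact.

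**(T)** If $U(z,\theta)\le Bw(J)^{5/3}$ for one $\theta\in G\cap J$, then $(z,\theta')$ is $CB$-tame for $J$ for at least half of the $\theta'\in G\cap J$.

Write $J_m(\theta)$ for the cube $m$ generations below $J$ which contains $\theta$.

**Lemma 5.6.** *For each $B$ there are $c_B,C_B>0$ with the following property. Suppose that $(z_0,\theta)$ is $B$-tame for $J$, that $20r\le r_0$, and that $D_J(z_0;\mathcal C(z_0,\theta,20r))\le\Delta\le c_B$. Then, for $m\ge0$ with $2^{-m}\Delta\ge\epsilon$,*

$$|\{z\in\mathcal C(z_0,\theta,10r):\|z-z_0\|_{J_m(\theta)}>r\}|\le C_B(2^{-m}\Delta)^{6/5}r.$$

**Proof.** Take $r=1$. Let $\mathcal C_m$ be the cell about $z_0$ of radius $10+1/(m+1)$, and put

$$a_m=\int_{\mathcal C_m}\min\{1,\|z-z_0\|_{J_m}\}\,dz,\qquad b_m=|\{z\in\mathcal C_{m+1}:\|z-z_0\|_{J_m}>1\}|.$$

Then $a_0\lesssim\Delta$ and $a_{m+1}\le a_m/2+b_m$.

For a particle counted by $b_m$, choose $J'\subset J_m$ containing $\theta$ with $\|z-z_0\|_{J'}\approx c(m+1)^{-2}$. Put $\Delta'=C(m+1)^4(a_m+\epsilon)$. As long as $\Delta'$ is small, Lemma 5.5 applies and gives $U(z,\theta)\gtrsim w(J')^{5/3}(\Delta')^{-5/4}$. By tameness and $M_2U\lesssim U$,

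$$b_m\lesssim B(m+1)^5(a_m+\epsilon)^{5/4}.$$

If $c_B$ is small, induction gives $a_m\lesssim2^{-m}\Delta$ in the stated range. This keeps $\Delta'$ small and proves the bound for $b_m$. $\square$

## 6. Estimates for moving intervals, cont.

We prove Proposition 5.2 by contradiction. Suppose that $U<4W$ at a regular point $(z_*,\theta_*)$. Then this point is foreign on some cube $J_*$, with some radius $r_*$, and $U(z_*,\theta_*)\le5w(J_*)^{5/3}$.

**Choice of a window.** By (T), choose $\theta_1$ such that $(z_*,\theta_1)$ is $O(1)$-tame for $J_*$. With $\mathcal C_r=\mathcal C(z_*,\theta_1,r)$, put

$$\overline D_J(r)=r^{-1}\int_{\mathcal C_r}D_J(z;\mathcal C_r)\,dz.$$

Let $\delta_0$ be a small constant. We claim that $\overline D_{J_*}(100r_*)\ge\delta_0$. Otherwise $D_{J_*}(z_0;\mathcal C_{100r_*})\lesssim\delta_0$ for some $z_0$, and there are two cases.

- If $\|z_*-z_0\|_{J_*}\le r_*/1000$, Lemma 5.4 gives $D_{J_*}(z_*;\mathcal C(z_*,\theta_*,r_*))<1/100$. This contradicts the choice of $r_*$.
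- Otherwise choose $J'\subset J_*$ containing $\theta_1$ with $cr_*\le\|z_*-z_0\|_{J'}\le r_*$. Then Lemma 5.5 contradicts tameness.

Let $J\subset J_*$ be the smallest cube containing $\theta_1$ such that $\overline D_J(r)\ge\delta_0$ for some $r\in[r_*,r_0]$. By Lemma 5.1(iii) this cube exists, and $r\lesssim\epsilon^2r_0/\delta_0$. Minimality and Lemma 5.1(ii) give $\overline D_J(1000r)\lesssim\delta_0$. By Chebyshev's inequality there is $z_0\in\mathcal C_r$ with

$$U(z_0,\theta_1)\lesssim U(z_*,\theta_1),\qquad D_J(z_0;\mathcal C_{1000r})\lesssim\delta_0.$$

By (T), there is $G'\subset G\cap J$ with $|G'|\ge|G\cap J|/2$, such that $(z_0,\theta)$ is $B$-tame for $J$ for all $\theta\in G'\cup\{\theta_1\}$. The constant $B$ does not depend on $\delta_0$. So for small $\delta_0$, Lemma 5.4 allows us to apply Lemma 5.6 at each of these times, with $\Delta=C\delta_0$.

Rescale so that $r=\operatorname{diam}J=1$. Measure positions by $g_z=\gamma_z-\gamma_{z_0}$, and put $b_z=\nabla g_z$. Let $\mathcal S$ be the set of particles in $\mathcal C_r$ with $\|z-z_0\|_J\le1$. They satisfy $|g_z|\le3$ on $J$. The rest of $\mathcal C_r$ has measure $O(\delta_0^{6/5})$. We now fix $\delta_0$ so small that

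$$\iint_{\mathcal S\times\mathcal S}\|z-\tilde z\|_J\,dz\,d\tilde z\ge\delta_0/2, \tag{6.1}$$

and allow constants to depend on it.

Let $\theta\in G'$ and $\mathcal I=[-10,10]$. Then $\int_{\mathcal I}|u_\theta-1|\lesssim\epsilon$, and

$$|\{z:g_z(\theta)\in\mathcal I,\ \|z-z_0\|_{J_m(\theta)}>1\}|\lesssim2^{-6m/5}\qquad(2^{-m}\ge\sqrt\epsilon). \tag{6.2}$$

The integral of $W$ over the particles in $\mathcal I$ is $O(w(J)^{5/3})$. In particular the irregular ones have measure $O(\epsilon^2)$.

Let $\mathcal F_m\subset\mathcal I$ be the set of positions of regular particles not foreign on $J_m(\theta)$. Put

$$\mu_m(\theta)=|\mathcal I\setminus\mathcal F_m|,\qquad\omega_m(\theta)=2^{(d-1)m}\frac{|G'\cap J_m(\theta)|}{|G'|}\le\frac{2w(J_m(\theta))}{w(J)}.$$

The bound on the integral of $W$ gives, for all $m$,

$$\mu_m\lesssim\omega_m^{-5/3}+\epsilon. \tag{6.3}$$

**The velocities are not constant.** By (6.1) and Lemma 5.3(i), $\mu_m\gtrsim4^{-m}$. For fixed $m$ and small $\epsilon$, (6.3) then gives $\omega_m\lesssim2^{6m/5}$. Since $6/5<d-1$, no ball of a certain fixed radius contains half of $G'$. By Lemma 5.1(i),

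$$\operatorname{av}_{G'}|b_z-b_{\tilde z}|\gtrsim\|z-\tilde z\|_J.$$

Let $h_0<h_1$ be large integers, to be chosen in this order. If $s\in\mathcal I$ is the position of a regular particle $z$, let $v_\theta(s)$ be $b_z(\theta)$, projected radially to the ball of radius $2^{h_1}$. Put $v_\theta(s)=0$ elsewhere. By (6.2), $\|v_\theta\|_{1.15}\lesssim1$. By (6.1) there is $G''\subset G'$ with $|G''|\gtrsim|G'|$ and

$$\inf_{a\in\mathbb R^{d-1}}\|v_\theta-a\|_{L^1[-3,3]}\gtrsim1\qquad(\theta\in G''). \tag{6.4}$$

**Thin cubes.** Give $G'$ the uniform probability measure, and let $m_0$ be a large constant. Call a cube $J'$ *thin* if all but a fraction $2^{-m_0}$ of $G'\cap J'$ lies within $2^{-m_0}\operatorname{diam}J'$ of some hyperplane.

By Cauchy–Schwarz, the conditional mean of $(\omega_m/\omega_{m+m_0})^{1/2}$ given $J_m$ is at most $1$. If $J_m$ is thin, it is at most $C2^{-m_0/2}\le2^{-2m_0/5}$. We apply the maximal inequality to the resulting supermartingale along the multiples of $m_0$. Outside a set of measure $|G''|/4$ we obtain, for all $m$ and $h$,

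$$J_{m-h}(\theta),\dots,J_m(\theta)\text{ all thin}\quad\Longrightarrow\quad\omega_m(\theta)\gtrsim2^{4h/5}. \tag{6.5}$$

Let $k^*(\theta)\le\infty$ be the least $k\ge0$ such that $J_{k+h}(\theta)$ is thin for every $h\in[h_0,h_1]$.

**Conservation of mass.** We show that $v_\theta$ hardly oscillates at frequencies below $2^{k^*}$.

Take a compactly supported orthonormal wavelet basis of high smoothness [6]. Dilate it so that the functions of level $k\ge0$ have supports of length at most $2^{-k}$. Let $\mathcal T_k$ consist of the compactly supported primitives of those level $k$ wavelets which meet $[-3,3]$. We normalize them as $\zeta(s)=\Psi(2^ks-\nu)$; here $\int\Psi=0$. Add to $\mathcal T_0$ the finitely many compactly supported primitives of differences of two level $0$ scaling functions which meet $[-3,3]$. Each $\zeta\in\mathcal T_k$ is supported in an interval $I_\zeta\subset[-4,4]$ of length $\approx2^{-k}$.

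The *square function* of numbers $a_\zeta$ is $(\sum|a_\zeta|^21_{I_\zeta})^{1/2}$. Let $S_\theta$ be the square function of the numbers $\int v_\theta\zeta'$, over $\zeta\in\mathcal T_k$ with $k<k^*(\theta)$.

**Lemma 6.1.** *If $\epsilon$ is small in terms of $h_1$, then $\operatorname{av}_{G'}\|S_\theta\|_{1.1}\lesssim2^{-ch_0}$. The constants are independent of $h_0$ and $h_1$.*

**Proof.** Fix $h\in[h_0,h_1]$. Let $\mathcal Z_h$ be the set of particles with $\|z-z_0\|_{J_h(\theta)}\le1$. Let $u_\theta^h$ and $v_\theta^h$ be the densities in $s$ of the measures $dz$ and $b_z(\theta)\,dz$ on $\mathcal Z_h$. By (6.2),

$$\|u_\theta^h-1\|_{L^1(\mathcal I)}\lesssim2^{-6h/5},\qquad\|v_\theta^h-v_\theta\|_{L^1(\mathcal I)}\lesssim2^{-h/5}. \tag{6.6}$$

For $\zeta\in\mathcal T_k$ put $C_\zeta(\theta)=2^k\int(u_\theta^h-1)\zeta$. Let $\theta'\in J_{k+h}(\theta)$ and $e=2^{k+h}(\theta'-\theta)$. The set $\mathcal Z_h$ is the same at both times, and Taylor's formula gives

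$$\Big|C_\zeta(\theta')-C_\zeta(\theta)-2^{-h}e\cdot\int v_\theta^h\zeta'\Big|\le R_\zeta(\theta), \tag{6.7}$$

where the square function of the $R_\zeta(\theta)$ has $L^{1/2}$ quasinorm $O(2^{-6h/5})$.

To verify this bound, split $\mathcal Z_h$ into the classes $\mathcal Z_n\setminus\mathcal Z_{n-1}$, $0\le n\le h$, with $\mathcal Z_{-1}=\emptyset$. Class $n$ has mass $O(2^{-6n/5})$ in $\mathcal I$. On it we have $|b_z|\le2^n$ and

$$2^kg_z(\theta')=2^kg_z(\theta)+2^{-h}e\cdot b_z(\theta)+O(2^{-k}4^{n-h}).$$

The last term contributes $O(4^{n-h}2^{-6n/5})$ to the $L^1$ norm of the square function, after summing in $k$.

The rest of the remainder for one particle is $4^{n-h}\,\Xi(2^kg_z(\theta)-\nu,\,e,\,2^{-n}b_z(\theta))$, where

$$\Xi(x,e,\beta)=(e\cdot\beta)^2\int_0^1(1-a)\Psi''(x+a2^{n-h}e\cdot\beta)\,da.$$

This function is uniformly smooth, and has compact support and mean zero in $x$. Expand it in a Fourier series in $(e,\beta)$. Each term produces a Littlewood–Paley square function of a function of $L^1$ norm $O(2^{-6n/5})$. By the weak type $(1,1)$ inequality, the total $L^{1/2}$ quasinorm is $O(4^{n-h}2^{-6n/5})$. Summing over $n\le h$ proves the bound.

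By (6.6), the square function of the $C_\zeta(\theta)$ obeys the same bound. Let $\mathcal X$ be the set of $(s,\theta)\in\mathcal I\times G'$ at which one of these two square functions exceeds $2^{-1.1h}$. Its measure is $O(2^{-h/20})$. Let $\mathcal X^*$ be $\mathcal X$ together with the set where the dyadic maximal function of $1_{\mathcal X}$ in $\theta$, relative to $G'$, exceeds $2^{-m_0-1}$. Its measure is also $O(2^{-h/20})$.

Suppose that $(s,\theta)\notin\mathcal X^*$, that $s\in I_\zeta$, and that $J_{k+h}(\theta)$ is not thin. Then a fixed proportion of the $\theta'\in G'\cap J_{k+h}(\theta)$ satisfy both $(s,\theta')\notin\mathcal X$ and

$$\Big|e\cdot\int v_\theta^h\zeta'\Big|\ge2^{-m_0}\Big|\int v_\theta^h\zeta'\Big|.$$

So (6.7) gives

$$\Big|\int v_\theta^h\zeta'\Big|^2\lesssim4^h\Big(|C_\zeta(\theta)|^2+R_\zeta(\theta)^2+\operatorname{av}_{G'\cap J_{k+h}(\theta)}|C_\zeta|^21_{\mathcal X^c}(s,\cdot)\Big).$$

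Sum over these $\zeta$ and integrate outside $\mathcal X^*$. The result is $O(4^h2^{-2.2h})=O(2^{-h/5})$.

By (6.6) and the weak type inequality, we may replace $v_\theta^h$ by $v_\theta$, at the cost of an error $2^{-ch}$ outside a set of measure $O(2^{-ch})$. For each $k<k^*(\theta)$ there is some $h\in[h_0,h_1]$ for which $J_{k+h}(\theta)$ is not thin. Summing over $h$ gives

$$\operatorname{av}_{G'}\int\min\{1,S_\theta\}\,ds\lesssim2^{-ch_0}.$$

Finally $\|S_\theta\|_{1.15}\lesssim\|v_\theta\|_{1.15}\lesssim1$, and Hölder's inequality completes the proof. $\square$

**Conclusion of the proof of Proposition 5.2.** Choose $\theta\in G''$ such that (6.5) holds and $\|S_\theta\|_{1.1}\lesssim2^{-ch_0}$. Take $h_0$ large. If $k^*=\infty$, the wavelet characterization of $L^{1.1}$ contradicts (6.4). So $k^*$ is finite; put $m=k^*+h_1$.

By Lemma 5.3(ii), $v_\theta$ agrees on $\mathcal F_m$ with a function $\tilde v$ on $\mathcal I$ such that

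$$|\tilde v|\le2^{h_1},\qquad\operatorname{Var}\tilde v\lesssim2^m\mu_m+\epsilon.$$

The projections onto the scaling spaces are uniformly bounded on $L^1$. The projection of level $k$ approximates $\tilde v$ in $L^1[-3,3]$ to within $O(2^{-k}\operatorname{Var}\tilde v)$. Hence

$$\inf_a\|v_\theta-a\|_{L^1[-3,3]}\lesssim\|S_\theta\|_{1.1}+\|v_\theta-\tilde v\|_1+2^{-k^*}\operatorname{Var}\tilde v\lesssim2^{-ch_0}+2^{h_1}\mu_m+\epsilon.$$

For $k^*=0$ the first inequality is immediate. We fix $h_0$ so large that (6.4) forces $2^{h_1}\mu_m\gtrsim1$.

The cubes $J_{k^*+h_0}(\theta),\dots,J_m(\theta)$ are all thin. By (6.5) and (6.3),

$$1\lesssim2^{h_1}\big(2^{-\frac43(h_1-h_0)}+\epsilon\big).$$

This is false if $h_1$ is large and $\epsilon$ is then small. This proves Proposition 5.2, and with it Propositions 4.1, 3.1 and 2.1 and the two theorems. $\square$

## References

1. J. Bourgain, *Estimations de certaines fonctions maximales*, C. R. Acad. Sci. Paris **301** (1985), 499–502.
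2. J. Bourgain, *Averages in the plane over convex curves and maximal operators*, J. Analyse Math. **47** (1986), 69–85.
3. C. Fefferman and E. M. Stein, *$H^p$ spaces of several variables*, Acta Math. **129** (1972), 137–193.
4. J. García-Cuerva and J. L. Rubio de Francia, *Weighted norm inequalities and related topics*, North-Holland, Amsterdam, 1985.
5. Y. Heo, F. Nazarov and A. Seeger, *Radial Fourier multipliers in high dimensions*, Acta Math. **206** (2011), 55–92.
6. Y. Meyer, *Wavelets and operators*, Cambridge Univ. Press, Cambridge, 1992.
7. M. Pramanik, K. Rogers and A. Seeger, *A Calderón–Zygmund estimate with applications to generalized Radon transforms and Fourier integral operators*, Studia Math. **202** (2011), 1–15.
8. J. Roos and A. Seeger, *Problems on spherical maximal functions*, arXiv:2511.11283.
9. A. Seeger, T. Tao and J. Wright, *Endpoint mapping properties of spherical maximal operators*, J. Inst. Math. Jussieu **2** (2003), 109–144.
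10. A. Seeger, S. Wainger and J. Wright, *Pointwise convergence of spherical means*, Math. Proc. Camb. Phil. Soc. **118** (1995), 115–124.
11. A. Seeger, S. Wainger and J. Wright, *Spherical maximal operators on radial functions*, Math. Nachr. **187** (1997), 241–265.
12. E. M. Stein, *Maximal functions: spherical means*, Proc. Nat. Acad. Sci. **73** (1976), 2174–2175.
13. E. M. Stein, *Harmonic analysis: Real variable methods, orthogonality and oscillatory integrals*, Princeton Univ. Press, Princeton, 1993.
14. T. Tao, *A quantitative version of the Besicovitch projection theorem via multiscale analysis*, Proc. London Math. Soc. **98** (2009), 559–584.
15. *Failure of weak type $(1,1)$ for the lacunary spherical maximal operator*, arXiv:2612.26394.
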